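\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\A}{\mathcal A}
\newcommand{\Z}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Symmetry For The Critical Fractional $p$-Laplace Equation]{Radial Symmetry For The Critical Fractional $p$-Laplace Equation Without Finite Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study positive solutions of $(-\Delta)_p^su=u^{p^*-1}$ in $\R^N$, where $N\ge2$, $0<s<1$, $1<p<N/s$ and $p^*=Np/(N-sp)$, with no assumption on their energy, global boundedness or decay. We prove that every solution is comparable at infinity either to $|x|^{-(N-sp)/(p-1)}$ or to $|x|^{-(N-sp)/p}$. If $s>\frac12-\frac1p$, in particular if $p\le2$ or $s\ge\frac12$, every solution is radially symmetric about a point. This extends the symmetry theorem of Caffarelli, Gidas and Spruck to the fractional $p$-Laplacian. For the remaining exponents we prove symmetry of all solutions with the faster decay. The Kelvin transform is not available. We replace it by a nonlocal excess argument at the points of concentration, combined with an integral estimate for the asymmetry of level sets.
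\end{abstract}
\maketitle

\section{Introduction}

The regularity theory of nonlinear nonlocal equations has advanced quickly over the last decade, while much less is known about their entire solutions. The model operator is the fractional $p$-Laplacian
\[
(-\Delta)^s_pu(x)=2\,\mathrm{P.V.}\int_{\R^N}\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{N+sp}}\,dy .
\]
This article concerns the Euler--Lagrange equation of the fractional Sobolev inequality,
\begin{equation}\label{eq}
(-\Delta)^s_pu=u^{p^*-1},\quad u>0\quad\text{in }\R^N,\qquad p^*=\frac{Np}{N-sp}.
\end{equation}
Solutions of \eqref{eq} arise as limits in blow-up arguments, which need not provide any energy bound. One would therefore like to know whether all of them are radial.

We first recall the earlier work. For the Laplacian, Caffarelli, Gidas and Spruck \cite{CGS} proved symmetry with no condition at infinity. Chen, Li and Ou \cite{CLO} and Li \cite{Li} treated the fractional Laplacian. These proofs use conformal invariance, which is lost when $p\ne2$. For the $p$-Laplacian, solutions of finite energy were classified in \cite{DMMS,Ve,Sc}. Removing the energy assumption proved to be a separate problem; see \cite{CMR,Ou} for restricted ranges of $p$, and \cite{Le} for recent progress. The differential identities used in \cite{CMR,Ou} have no known nonlocal counterpart.

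For $s<1$ and $p\neq2$, Brasco, Mosconi and Squassina \cite{BMS} obtained the symmetry and sharp decay of the Sobolev minimizers. Asymptotics in the presence of a Hardy potential are studied in \cite{LSW}. Symmetry results by moving planes require additional hypotheses on the solution or the nonlinearity, see \cite{CL,BRS}. As far as we know, neither symmetry nor even boundedness has been established for general solutions of \eqref{eq} for any $p\ne2$. Set
\[
\gamma=\frac{N-sp}{p},\qquad\kappa=\frac{N-sp}{p-1}.
\]

\begin{theorem}\label{decay}
Let $N\ge2$, $0<s<1$, $1<p<N/s$, and let $u$ be a locally bounded weak solution of \eqref{eq}. Then exactly one of the following holds:
\begin{itemize}
\item[(i)] $u$ has finite energy and $u\asymp(1+|x|)^{-\kappa}$;
\item[(ii)] $u\asymp(1+|x|)^{-\gamma}$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{main}
In the setting of Theorem \ref{decay}, suppose that one of the following conditions holds:
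\begin{itemize}
\item[(a)] $s>\frac12-\frac1p$;
\item[(b)] $\liminf_{|x|\to\infty}|x|^\gamma u(x)=0$.
\end{itemize}
Then $u$ is radially symmetric and nonincreasing about some point of $\R^N$.
\end{theorem}

Part (a) settles the symmetry question for all $s$ when $p\le2$, and for all $p$ when $s\ge\frac12$. Part (b) covers all solutions of finite energy, for all exponents. Two questions are left open. We do not know whether (ii) occurs for some $p\ne2$, and we do not prove symmetry in case (ii) when $s\le\frac12-\frac1p$. Condition (a) is used only to justify a Pohozaev identity; the same condition appears in Ortega's identity on bounded domains \cite{Or}.

Let us describe the proof. The main task is to exclude solutions with many peaks. When the peaks are far apart their interaction is very weak, and we detect it by a method from boundary regularity. Dhanya, Jana, Kumar and Tiwari \cite{DJKT}, building on Iannizzotto, Mosconi and Squassina \cite{IMS20}, control the oscillation of $u/\mathrm d_\Omega^s$ through a nonlocal excess: by the superposition principle, a surplus of $u$ over a barrier away from a point acts as a forcing term near that point. They handle the lack of homogeneity by dividing by the height of the solution, so that one term of the equation disappears in the limit. Here the same normalization turns a peak into a pole of an $(s,p)$-harmonic function $G$. The fundamental solution $\Gamma=|x|^{-\kappa}$ takes the place of $\mathrm d^s_\Omega$. The excess argument shows that $G-a\Gamma$ has a limit at the pole for a suitable $a$, and that this limit is positive unless $G=a\Gamma$. An inequality of Pohozaev type forces the limit to vanish. This last scheme is that of Schoen's blow-up analysis, see \cite{LZ}. For poles of $p$-harmonic functions see \cite{KV}, and for two-sided bounds in the nonlocal case see \cite{KL}.

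Peaks which interact strongly are counted by an estimate for the asymmetry of level sets. The idea of comparing pairs of intervals of superlevel sets on parallel lines comes from OpenAI's proof of the Lane--Emden conjecture \cite{OA}. It was developed in \cite{MW}, and in \cite{GHPY} for the critical Lane--Emden system. Those works use linear potential representations, whereas we build the intervals into a test function. The underlying monotonicity is that of continuous Steiner symmetrization \cite{Br}; see \cite{DV} for Gagliardo seminorms and \cite{XY} for a recent application to the $p$-Laplacian.

Section \ref{prelim} fixes notation and lists the known results that we use. Section \ref{est} contains universal estimates. The asymmetry bound is proved in Section \ref{asym}, and poles are analysed in Section \ref{pole}. Theorems \ref{decay} and \ref{main} are proved in Sections \ref{upper} and \ref{symm}. The Appendix contains two auxiliary lemmas.

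\section{Preliminaries}\label{prelim}

We write $\LL=(-\Delta)_p^s$, $J(t)=|t|^{p-2}t$, $K(z)=|z|^{-N-sp}$ and $Dv=v(x)-v(y)$. In double integrals, kernels are evaluated at $x-y$. Put
\[
[v]_U^p=\iint_{U\times U}|Dv|^pK,\qquad [v]=[v]_{\R^N},\qquad \langle\LL v,\phi\rangle=\iint J(Dv)\,D\phi\,K .
\]
The functions of finite energy form the space $D^{s,p}=\{v\in L^{p^*}(\R^N):[v]<\infty\}$, in which $C_c^\infty$ is dense. The tail space is defined by $\int|v|^{p-1}(1+|x|)^{-N-sp}dx<\infty$. Equations and inequalities for $\LL v$ in an open set $U$ are meant weakly, for $v\in W^{s,p}_{\rm loc}(U)$ in the tail space. We use the following known facts.

\begin{itemize}
\item[(P1)] \emph{Comparison} \cite{KKP}. If $U$ is bounded, $V,W$ are continuous on $\overline U$, $\LL V\le\LL W$ in $U$ and $V\le W$ in $U^c$, then $V\le W$.
\item[(P2)] \emph{Superposition} \cite{IMS16,DJKT}. If $V=W$ near $\overline U$, then in $U$
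\[
\LL W=\LL V+2\int\big[J(V(x)-W(y))-J(V(x)-V(y))\big]K(x-y)\,dy .
\]
\item[(P3)] \emph{Supersolutions} \cite{DKP,KKP}. If $v\ge0$ and $\LL v\ge0$ in $\R^N$, then for $0<q<N/\kappa$ and $T>0$,
\[
\Big(\fint_{B_R}v^q\Big)^{1/q}\le C_q\inf_{B_R}v,\qquad[\min\{v,T\}]_{B_R}\le CTR^\gamma .
\]
\item[(P4)] \emph{Interior estimates} \cite{Co}. If $v\ge0$ in $\R^N$ and $|\LL v|\le\Lambda$ in $B_{2R}$, then, with $\alpha_0=\alpha_0(N,s,p)>0$,
\[
\sup_{B_R}v+R^{\alpha_0}[v]_{C^{\alpha_0}(B_R)}+R^{-\gamma}[v]_{B_R}\le C\Big(\inf_{B_R}v+(R^{sp}\Lambda)^{\frac1{p-1}}\Big).
\]
\item[(P5)] \emph{Pointwise evaluation} \cite{KKL,BM}. Where $v$ is $C^{1,1}$ with nonzero gradient, $\LL v$ is given by the principal value. Suppose that $\LL v\ge f$ near $x_0$, with $v,f$ continuous there, and that $P\in C^2$ touches $v$ from below at $x_0$ in a small ball $B_\rho(x_0)$, with $\nabla P(x_0)\ne0$. Then the function $P_\rho$, equal to $P$ in this ball and to $v$ outside, satisfies $\LL P_\rho(x_0)\ge f(x_0)$.
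\item[(P6)] \emph{Fundamental solution} \cite{BMS,DQ}. The function $\Gamma=|x|^{-\kappa}$ solves $\LL\Gamma=0$ in $\R^N\setminus\{0\}$.
\end{itemize}

We write $\LL V=\mu\delta_0+f$ in $B_R$ if $V\in W^{s,p}_{\rm loc}(B_R\setminus\{0\})$ belongs to the tail space and $\langle\LL V,\phi\rangle=\mu\phi(0)+\int f\phi$ for all $\phi\in C_c^\infty(B_R)$ that are constant near $0$. This pairing passes to the limit along sequences which converge in the tail space and are bounded in $W^{s,p}_{\rm loc}(B_R\setminus\{0\})$. By (P6), $\LL\Gamma=c_\Gamma\delta_0$. Taking $\phi$ radially nonincreasing shows that $c_\Gamma>0$.

\medskip\noindent\underline{\textbf{Notation}}

\noindent Throughout, $N\ge2$, $r=p^*-1$, and $q\in(p-1,N/\kappa)$ is fixed. A \emph{solution} is a locally bounded weak solution of \eqref{eq}; it is continuous by (P4). We set $m(x,R)=\inf_{B_R(x)}u$. If $u$ is a solution, so is every \emph{rescaling} $R^\gamma u(x_0+R\,\cdot)$. The letters $c,C$ denote positive constants. In the statements of lemmas and propositions they depend only on $N,s,p$ unless otherwise indicated.

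\section{Some Universal Estimates}\label{est}

The estimates of this section come from two barriers, the torsion function and a modification of $\Gamma$.

\begin{lemma}\label{univ}
Let $u$ be a solution, $x_0\in\R^N$ and $0<\rho\le R$.
\begin{itemize}
\item[(i)] $\big(\fint_{B_R(x_0)}u^q\big)^{1/q}\le C_0R^{-\gamma}$.
\item[(ii)] $m(x_0,\rho)\le C(R/\rho)^\kappa m(x_0,R)$.
\item[(iii)] If $u\le AR^{-\gamma}$ in $B_{3R}(x_0)$, then the left side of {\rm(P4)}, for $u$ on $B_R(x_0)$, is at most $C_A\,m(x_0,R)$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $x_0=0$. For (i) let $R=1$ and $m=m(0,1)$. Let $\tau$ solve $\LL\tau=1$ in $B_1$, $\tau=0$ outside. By comparison $u\ge m^{r/(p-1)}\tau$, so (P3) gives $m\ge cm^{r/(p-1)}$. Since $r>p-1$, we get $m\le C$, and (i) follows from (P3).

For (ii) let $\rho=1$. Let $\psi=\Gamma$ outside $B_{1/2}$ and $\psi=M$ in $B_{1/2}$. Since $\Gamma^{p-1}$ is integrable on $B_{1/2}$, (P2) gives $\LL\psi\le0$ in $\{|x|>3/4\}$ for a large constant $M\ge2^\kappa$. By (P1), $u\ge m(0,1)\psi/M-\eps$ for every $\eps>0$.

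For (iii) let $R=1$, let $\bar x$ maximize $(3-|x|)^\kappa u(x)$ in $B_3$, and put $\rho=\eps(3-|\bar x|)$ with $\eps\le1/4$. In $B_{2\rho}(\bar x)$ we have $u\le2^\kappa u(\bar x)$, hence $\LL u\le C_Au(\bar x)^{p-1}$. If $\eps=\eps(A)$ is small, (P4) and (ii) give
\[
u(\bar x)\le Cm(\bar x,\rho)\le C\rho^{-\kappa}m(\bar x,4)\le C\rho^{-\kappa}m(0,1).
\]
Thus $u\le C_Am(0,1)$ in $B_2$, and (P4) applies once more.
\end{proof}

\begin{lemma}\label{compact}
Let $u_k$ be solutions, $m_k=\inf_{B_1}u_k$ and $v_k=u_k/m_k$. A subsequence of $v_k$ converges a.e.\ and in the tail space to a function $G$. In any open set where $(u_k)$ is locally uniformly bounded, the convergence is locally uniform and $(v_k)$ is bounded in $W^{s,p}_{\rm loc}$.
\end{lemma}

\begin{proof}
By (P3), the truncations of $v_k$ are precompact in $L^p_{\rm loc}$, and $\fint_{B_R}v_k^q\le C$ for all $R\ge1$. As $q>p-1$, this proves the first assertion. The second follows from Lemma \ref{univ}(ii),(iii).
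\end{proof}

We call $G$ a \emph{normalized limit} of $(u_k)$. By Lemma \ref{univ}(ii), normalizing on another fixed ball changes $G$ only by a positive factor. We pass to subsequences without comment.

Finally, if $0\le\Phi\in D^{s,p}$ and $\LL\Phi=\nu\in L^1\cap L^\infty$, then testing with $\min\{\Phi,t\}$ and using the Sobolev inequality gives
\begin{equation}\label{weak}
|\{\Phi>t\}|\le C\big(\|\nu\|_{L^1}^{1/(p-1)}/t\big)^{N/\kappa},\qquad\inf_{B_R(x)}\Phi\le C\|\nu\|_{L^1}^{1/(p-1)}R^{-\kappa}.
\end{equation}

\section{The Asymmetry Bound}\label{asym}

Given a unit vector $e$, write $x=(x_1,x')$ with $x_1=x\cdot e$. The symbol $\fint de$ denotes the average over the unit sphere. Let $w\ge0$ be continuous outside a closed countable set; almost every line misses this set. For $0<t<w(x)$, let $I=I(x,t)$ be the component of $\{w(\cdot,x')>t\}$ containing $x_1$. If $I$ is bounded, let $c_I$ be its midpoint. For $S\subset\R$ put
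\[
\theta(S,c,\varrho)=\int_0^\varrho|\chi_S(c+\tau)-\chi_S(c-\tau)|\,d\tau .
\]
For $E\subset\R^N$ and $\varrho>0$ we define the \emph{asymmetry}
\begin{multline*}
\A(w;E,\varrho)=\varrho^{-N-sp-2}\fint\int_E\iint_{0<t'<t<w(x)}(t-t')^{p-2}\chi_{\{|I|<\varrho\}}\\
\times\int_{|y'-x'|<\varrho}\theta\big(\{w(\cdot,y')>t'\},c_I,\varrho\big)^3\,dy'\,dt'\,dt\,dx\,de .
\end{multline*}
It is invariant when $w$, $E$ and $\varrho$ are rescaled together. Moreover $\varrho^{N+sp+2}\A$ is nondecreasing in $E$ and $\varrho$.

\begin{lemma}\label{rigid}
{\rm(i)} If $w_k\to w$ locally uniformly outside a closed countable set, then $\A(w;E,\varrho)\le\liminf\A(w_k;E,\varrho)$.

{\rm(ii)} Let $w\not\equiv0$ and $|\{w>t\}\cap B_R|=o(R^N)$ for each $t>0$. If $\A(w;B_j\setminus B_{1/j},j)=0$ for all $j\in\mathbb N$, then $w$ is radially symmetric and nonincreasing about a point.
\end{lemma}

\begin{proof}
(i) Fix a line missing the exceptional set. If $t$ is not one of the countably many local minimum values of $w$ on it, and $I(x,t)$ is bounded, then the corresponding intervals of $w_k$ converge to $I(x,t)$. On any such line, $\chi_{\{w_k>t'\}}\to\chi_{\{w>t'\}}$ a.e.\ for all but countably many $t'$. Apply Fatou's lemma.

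(ii) By the density assumption, $I(x,t)$ is bounded for a.e.\ $e$. Hence for a.e.\ $e$, which we call good, and a.e.\ $(x,t)$, the function $\min\{w,t\}$ is symmetric about the hyperplane $\{y_1=c_I\}$.

Fix $0<t_0<\sup w$. Then $w_0=\min\{w,t_0\}$ has a hyperplane of symmetry orthogonal to each good $e$. If $\xi\neq0$ were a period of $w_0$, then $2(\xi\cdot e)e$ would be a period for every good $e$. There would be $N$ independent periods, against the density assumption. Composing the reflections for an orthonormal basis of good vectors, we find a centre of symmetry $x_0$ of $w_0$. It is unique, as there are no periods. So it is independent of $t_0$ and lies on every hyperplane of symmetry. Thus $c_I=x_0\cdot e$ for a.e.\ $(e,x,t)$. This says that, for a.e.\ $e$, the function $w$ is symmetric about $\{y_1=x_0\cdot e\}$ and nonincreasing away from it. The claim follows.
\end{proof}

Fix a radial $\zeta\in C_c^\infty(B_1)$ with $0\le\zeta\le1$ and $\zeta=1$ in $B_{1/2}$. Put
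\[
K_\infty=(K-1)_+,\qquad K_n(z)=\big((|z|^2+n^{-2})^{-\frac{N+sp}2}-1\big)_+ ,
\]
and let $\LL_\infty,\LL_n$ be the operators with these kernels.

\begin{proposition}\label{key}
Let $w\ge0$ be continuous with $\LL w\ge g(w)$ in $\R^N$, where $g\ge0$ is continuous. Let $\alpha:[-1,1]\to[0,1]$ be continuous and extended by zero, $\Lambda=\int\alpha$, and $\eta(x)=\alpha(x_1)\zeta(x)$. Let $E_i$ be finitely many disjoint measurable sets and $\varrho_i\le1/4$. Assume that $\eta=1$ in $B_{2\varrho_i}(x)$ for all $x\in E_i$ and all $e$. Then
\begin{multline}\label{keyeq}
c\sum_i\A(w;E_i,\varrho_i)+\fint\!\int\eta\int_0^{w(x)}g(t)\chi_{\{|I|<2\}}\,dt\,dx\,de\\
\le\fint\Big[\frac2p\iint(Dw)_+^p\,\mathcal K_e+C\int\eta w^p+C\mathcal R_e\Big]de,
\end{multline}
where
\begin{align*}
\mathcal K_e&=\big(\eta(x_1,y')+\eta(y)\big)K_\infty+\Big(\int_{y_1}^{x_1}\eta(\tau,y')\,d\tau\Big)\partial_1K_\infty,\\
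\mathcal R_e&=\iint_{B_8\times B_8}\int_0^{w(x)}(t-w(y))_+^{p-1}\,\omega\,dt\;K\,dx\,dy,\\
\omega&=\min\{\Lambda,|I(x,t)|+|x-y|\}+\alpha(x_1)|x-y|.
\end{align*}
\end{proposition}

\begin{proof}
\emph{Step 1: the test function.} Fix $e$ and $L\in[1,2]$. On a line parallel to $e$, let $S$ be a finite union of bounded open intervals with disjoint closures. For an endpoint $b$ of a component $S'$, let $V_S(b)$ be the integral of $\eta$ over the points of $S'$ within distance $\min\{L,|S'|/2\}$ of $b$. Then
\begin{equation}\label{collar}
\sum_{b\in\partial S}V_S(b)=\int_{S^L}\eta,\qquad S^L=\{\tau\in S:\dist(\tau,S^c)<L\}.
\end{equation}
At a common endpoint, $V_S$ increases with $S$.

Let $v\le w$ be the locally Lipschitz approximation of Lemma \ref{infconv}, and put $S(x',t)=\{v(\cdot,x')>t\}\cap(-10,10)$. For each $x'$ and a.e.\ $t$ this set is of the above kind. Define
\[
h(x)=V_{S(x',v(x))}(x_1)\,|\partial_1v(x)|
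\]
where this makes sense and $\partial_1v\ne0$, and $h=0$ elsewhere. It is bounded and vanishes unless $|x_1|\le3$ and $|x'|\le1$. By the one-dimensional coarea formula and \eqref{collar}, for continuous $\phi\ge0$,
\begin{equation}\label{hphi}
\int\eta\int_0^{v(x)}\phi(t)\chi_{\{|I|<2\}}\,dt\,dx\le\int h\,\phi(v)\le\int\eta\int_0^{v(x)}\phi(t)\,dt\,dx .
\end{equation}
Next we use the identity
\[
\frac{J(t-v(y))}{p-1}=\int_0^t(t-t')^{p-2}\chi_{\{v(y)\le t'\}}\,dt'-\int_t^\infty(t'-t)^{p-2}\chi_{\{v(y)>t'\}}\,dt' .
\]
Apply the coarea formula, and exchange the names of the variables in the second term. This gives
\begin{equation}\label{layers}
\int h\,\LL_nv=2(p-1)\iint dx'dy'\iint_{0<t'<t}(t-t')^{p-2}\sum_I\mathcal D(I,S)\,dt'dt .
\end{equation}
Here $I=(a,b)$ runs through the components of $S(x',t)$, $S=S(y',t')$, and
\[
\mathcal D(I,S)=\int_{S^c}\big[V_I(a)k(\tau-a)+V_I(b)k(\tau-b)\big]d\tau-\sum_{\tau\in\partial S}V_S(\tau)\psi(\tau),
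\]
with $k=K_n(\cdot,x'-y')$ and $\psi=k*\chi_I$. All integrals converge absolutely. The restriction to $(-10,10)$ has no effect, since $K_n$ is supported in $\overline B_1$.

\emph{Step 2: an inequality on two lines.} Let $\eta_2=\eta(\cdot,y')$. On the line of $S$ consider $H=(c_I-\rho,c_I+\rho)$, with $\partial H\cap\partial S=\emptyset$. Apply \eqref{collar} to $S\cap H$ and to $H$. Since $(S\cap H)^L\supset S\cap H^L$, and $V_{S\cap H}\le V_S$ on $\partial S\cap H$, we obtain
\begin{equation}\label{oneD}
\sum_{\partial S\cap H}V_S\ge\sum_{\partial H\setminus S}V_H-\int_{H\setminus S}\eta_2+\mathsf d(\rho),\qquad\mathsf d(\rho)=\sum_{\partial H\cap S}(V_H-V_{S\cap H})\ge0 .
\end{equation}
The function $\psi$ is symmetric about $c_I$ and nonincreasing away from it. Multiply \eqref{oneD} by $|\psi'(c_I+\rho)|$ and integrate over $\rho>0$. Writing $W(\tau)=V_H(\tau)$ for $\rho=|\tau-c_I|$, we find
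\begin{equation}\label{Theta}
\mathcal D(I,S)+\int_0^\infty|\psi'(c_I+\rho)|\,\mathsf d(\rho)\,d\rho\le\int_{S^c}\Theta(y_1)\,dy_1,
\end{equation}
where
\[
\Theta(\tau)=V_I(a)k(\tau-a)+V_I(b)k(\tau-b)-W(\tau)|\psi'(\tau)|+\eta_2(\tau)\psi(\tau).
\]

Suppose that $I\times\{x'\}$ meets $E_i$, $|I|<\varrho_i$, $|x'-y'|<\varrho_i$ and $n\ge1/\varrho_i$. For $\rho<\varrho_i$ we have $\eta_2=1$ on $H$, so $\mathsf d(\rho)\ge\frac12|H\setminus S|\,\#(\partial H\cap S)$. Also
\[
|\psi'(c_I+\rho)|=k(\rho-|I|/2)-k(\rho+|I|/2)\ge c\rho|I|\varrho_i^{-N-sp-2}.
\]
The function $\theta=\theta(S,c_I,\rho)$ satisfies $\theta\le\min\{\rho,|H\setminus S|\}$ and $\partial_\rho\theta\le\#(\partial H\cap S)$. Hence the integral on the left of \eqref{Theta} is at least $c|I|\varrho_i^{-N-sp-2}\theta(S,c_I,\varrho_i)^3$. As the $E_i$ are disjoint, it is at least
\begin{equation}\label{gain}
c\sum_i|\{x_1\in I:x\in E_i\}|\;\chi_{\{|I|<\varrho_i,\ |x'-y'|<\varrho_i\}}\,\varrho_i^{-N-sp-2}\,\theta(S,c_I,\varrho_i)^3 .
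\end{equation}

\emph{Step 3: the bound for $\Theta$.} Let $\mathcal K_{e,n}$ be $\mathcal K_e$ with $K_n$ in place of $K_\infty$. We claim that
\begin{equation}\label{Thetabd}
\int_1^2\Theta(y_1)\,dL\le\int_I\big(\mathcal K_{e,n}+C\omega K\chi_{\{|x-y|<2\}}\big)\,dx_1 .
\end{equation}
By reflection we may take $y_1>c_I$, so that $|\psi'(y_1)|=k(y_1-b)-k(y_1-a)$. Let $X'=\eta_2$. If $L$ were infinite and $V_I$ were computed with $\eta_2$, then $\Theta(y_1)$ would equal
\[
\Big[(X(x_1)-X(y_1))\,k(x_1-y_1)\Big]_{x_1=a}^{x_1=b}+\eta_2(y_1)\psi(y_1)=\int_I\mathcal K_{e,n}\,dx_1 .
\]
There are two corrections.

First, a finite $L$ lowers $V_I(a)$, and it lowers $V_I(b)$ and $W(y_1)$ by $P(b)$ and $P(y_1)$ respectively, where $P(\tau)=X(\max\{c_I,\tau-L\})-X(c_I)$. So $\Theta$ increases by at most $(P(y_1)-P(b))|\psi'(y_1)|$. This is positive only if $y_1>\max\{b,c_I+1\}$. In that case
\[
\int_1^2\big(P(y_1)-P(b)\big)dL\le\int_1^2\big(X(y_1-L)-X(b-L)\big)dL\le\Lambda(y_1-b),
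\]
and $(y_1-b)|\psi'(y_1)|\le\int_I|y_1-x_1||k'(y_1-x_1)|\,dx_1\le C\int_IK\chi_{\{|x-y|<1\}}dx_1$. Moreover $|I|+|x-y|>1$ for $x_1\in I$, so $\Lambda\le2\omega$.

Second, let $d=|x'-y'|$. Computing $V_I$ on its own line changes $V_I(b)$ by at most $Cd\int_I\alpha$. If $|x_1-b|\le d$, then $k(y_1-b)\le CK\chi_{\{|x-y|<2\}}$. Considering the cases $|I|\le d$ and $|I|>d$, we get
\[
d\,k(y_1-b)\int_I\alpha\le C\int_I\big(d\,\alpha(x_1)+\min\{\Lambda,|I|\}\big)K\chi_{\{|x-y|<2\}}\,dx_1 .
\]
The same holds at $a$, and \eqref{Thetabd} follows. Both $\Theta$ and $\mathcal K_{e,n}$ vanish unless $|y_1|\le4$ and $|y'|\le2$, so the error term is needed only for $x,y\in B_8$.

\emph{Step 4: conclusion.} Insert \eqref{Theta}--\eqref{Thetabd} in \eqref{layers}, average over $L$, and use
\[
2(p-1)\iint_{0<t'<t}(t-t')^{p-2}\chi_{\{v(x)>t,\ v(y)\le t'\}}\,dt'dt=\frac2p(Dv)_+^p .
\]
Average over $e$ and let $n\to\infty$, using Lemma \ref{infconv} and \eqref{hphi} on the left of \eqref{layers}. We obtain \eqref{keyeq} for $v$, up to a term $o(1)$ as $v\to w$. The intervals of $v$ are contained in those of $w$, so we may use the latter in $\omega$ and in $\chi_{\{|I|<2\}}$. Finally $v\to w$ locally uniformly and in $W^{s,p}_{\rm loc}$, and Lemma \ref{rigid}(i) gives \eqref{keyeq}.
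\end{proof}

For $\alpha=\chi_{[-1,1]}$ we have $\eta=\zeta$. Since $z\cdot\nabla K=-(N+sp)K$, in this case
\begin{equation}\label{avg}
\frac2p\fint\mathcal K_e\,de\le\frac2{p^*}\zeta(x)K+C|x-y|K\chi_{B_8\times B_8}.
\end{equation}

\begin{corollary}\label{global}
Let $0\le w\in D^{s,p}$ be continuous and tend to $0$ at infinity. Assume $\LL w\ge g(w)$ in $\R^N$, with $g\ge0$ lower semicontinuous, and let $\widehat g(t)=\int_0^tg$. Then for all bounded $E$ and all $\varrho>0$,
\[
c\,\A(w;E,\varrho)+\int\widehat g(w)\le\frac1{p^*}[w]^p .
\]
\end{corollary}

\begin{proof}
By monotone approximation we may take $g$ continuous. Apply \eqref{keyeq} and \eqref{avg} to $R^\gamma w(R\,\cdot)$ and scale back. The condition $|I|<2$ becomes $|I|<2R$. The error weights are bounded by $C\min\{1,(|I|+|x-y|)/R\}$, which tends to zero pointwise as $R\to\infty$. Also $R^{-sp}\int_{B_R}w^p\to0$, because $w\in L^{p^*}$. We conclude by Fatou's lemma and dominated convergence.
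\end{proof}

\section{The Nonlocal Excess Near A Pole}\label{pole}

The main result of this section, Proposition \ref{neck}, says that a normalized limit of small solutions which has a pole is a multiple of $\Gamma$. We begin with a comparison principle in which a surplus far away compensates for a defect in the equation. Define the nonlocal excess
\[
\Ex(h,R)=\int_{|y|>R}h_+(y)K(y)\,dy .
\]

\begin{lemma}\label{excess}
There are $c_1,C_1>0$ with the following property. Let $U\subset B_{R/2}$ be open. Let $V,W$ be continuous on $\overline U$, with $V<W$ on $\partial U$ and $V\le W$ in $B_R\setminus U$. Assume
\begin{equation}\label{height}
V>2\sup_{B_R^c}\max\{|V|,|W|\}\quad\text{in }U .
\end{equation}
If $\LL V\le\LL W+\Lambda V^{p-2}$ in $U$, with $\Lambda<c_1\Ex(W-V,R)-C_1\Ex(V-W,R)$, then $V\le W$ in $U$.
\end{lemma}

\begin{proof}
Test with $\phi=(V-W)_+\chi_U$. The pairs in $U\times U$ give a nonnegative contribution, and $W<V$ where $\phi>0$. Hence
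\[
\Lambda\int V^{p-2}\phi\ge2\int_U\phi(x)\int_{U^c}\big[J(V(x)-V(y))-J(V(x)-W(y))\big]K\,dy\,dx .
\]
The bracket is nonnegative for $|y|<R$. For $|y|>R$ it is comparable to $V(x)^{p-2}(W-V)(y)$ by \eqref{height}, and $K(x-y)\asymp K(y)$. Therefore $\phi=0$.
\end{proof}

\begin{lemma}\label{lead}
Let $V\ge0$ in $\R^N$. Suppose that in $B_1$ we have $V\le A\Gamma$ and $\LL V=\mu\delta_0+f$, with $|f|\le A\Gamma^{p-1}$. Then $V/\Gamma\to(\mu/c_\Gamma)^{1/(p-1)}$ at the origin.
\end{lemma}

\begin{proof}
Let $a$ be the upper or the lower limit of $V/\Gamma$, attained along $x_j\to0$. By (P4), $|x_j|^\kappa V(|x_j|\,\cdot)$ converges in the tail space, and locally uniformly off $0$, to some $V_0$ with $\LL V_0=\mu\delta_0$. The function $V_0-a\Gamma$ has one sign and vanishes at a point of $\partial B_1$. If $a>0$, then (P5) at that point, (P6) and the strict monotonicity of $J$ give $V_0=a\Gamma$. If $a=0$, the same follows from the Harnack inequality in (P4). Thus $c_\Gamma a^{p-1}=\mu$ for both choices of $a$.
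\end{proof}

We now construct the barriers.

\begin{lemma}\label{barrier}
Let $F>0$ be continuous on $(0,\infty)$, with $F(t')\asymp F(t)$ for $t/2\le t'\le t$ and $\int_1^\infty F(t)t^{-N/\kappa}dt<\infty$. For small $\rho$ there are bounded functions $\varphi_\rho,\psi_\rho\ge0$ such that:
\begin{itemize}
\item[(i)] $\|\varphi_\rho\|_\infty\to0$ as $\rho\to0$, and $\LL(\Gamma+\varphi_\rho)\ge0$ in $\R^N\setminus\{0\}$;
\item[(ii)] $\psi_\rho=1$ near $0$ and $\psi_\rho=0$ outside $B_\rho$;
\item[(iii)] for $0\le\lambda\le c\rho^{-\kappa}$ we have, in $B_\rho\setminus\{0\}$,
\[
\LL(\Gamma+\lambda\psi_\rho)\le C\lambda\rho^{-sp}\Gamma^{p-2},\qquad\LL(\Gamma+\varphi_\rho-\lambda\psi_\rho)\ge F(\Gamma)-C\lambda\rho^{-sp}\Gamma^{p-2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\beta\in C^{1,1}$ with $|\beta'|\le\frac12$, and write $t=\Gamma(x)$, $\tau=\Gamma(y)$. Subtracting $(1+\beta'(t))^{p-1}\LL\Gamma(x)=0$ and using the mean value theorem, we get
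\[
\LL(\Gamma+\beta(\Gamma))(x)=\int a(x,y)|t-\tau|^{p-2}R_\beta\,K\,dy,\qquad R_\beta=\beta(t)-\beta(\tau)-\beta'(t)(t-\tau),
\]
with $c\le a(x,y)\le C$. As $R_\beta$ is linear in $\beta$, we may estimate two perturbations separately.

Let $\varphi_\rho=\beta_1(\Gamma)$, where
\[
\beta_1(t)=M\int_{\rho^{-\kappa}/2}^\infty\min\{t,\xi\}F(\xi)\xi^{-1-N/\kappa}\,d\xi .
\]
Both $\beta_1$ and $\beta_1'$ tend to zero uniformly as $\rho\to0$. By concavity $R_{\beta_1}\ge0$, which proves (i). For $t\ge\rho^{-\kappa}$ and $\tau\le t/4$ we have $R_{\beta_1}\ge c_FMF(t)t^{1-N/\kappa}$. The integral of $K$ over $\{\tau\le t/4\}$ is $ct^{sp/\kappa}$, and $(N-sp)/\kappa=p-1$. So $\beta_1$ contributes at least $F(t)$ if $M$ is large.

Let $\psi_\rho=\beta_2(\rho^\kappa\Gamma)$, with $\beta_2$ smooth and nondecreasing, $\beta_2=0$ on $[0,2]$ and $\beta_2=1$ on $[3,\infty)$. By scaling it remains to show that $\int|t-\tau|^{p-2}|R_{\beta_2}|K\,dy\le Ct^{p-2}$ for $t\ge1$. For $t\le6$, use $|R_{\beta_2}|\le C\min\{|t-\tau|^2,|t-\tau|\}$. For $t>6$ only the set $\{\tau<3\}$ contributes. There $|R_{\beta_2}|\le1$, $|t-\tau|\asymp t$ and $|x-y|\asymp|y|\ge c$.
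\end{proof}

\begin{proposition}\label{neck}
Let $u_k$ be solutions, locally uniformly bounded in a punctured ball about $0$, with $\inf_{B_1}u_k\to0$. If a normalized limit $G$ is unbounded near $0$, then $G=a\Gamma$ a.e.\ in $\R^N$ for some $a>0$.
\end{proposition}

\begin{proof}
After a dilation the punctured ball is $B_2\setminus\{0\}$. Constants in this proof may depend on the sequence, but not on $k$.

\emph{Step 1: the leading term.} The normalized functions satisfy $\LL v_k=\mu_k:=\sigma_kv_k^r$, with constants $\sigma_k\to0$. Hence $\mu_k\to0$ locally uniformly in $B_2\setminus\{0\}$. Passing to the limit in the weak formulation, we find $\mu\ge0$ such that $\LL G=\mu\delta_0$ in $B_2$ and $\int_{B_\rho}\mu_k\to\mu$ for $\rho\le1$. By Lemma \ref{univ}(ii) and (P4), $G\le C\Gamma$ in $B_1$.

For $x\in B_1\setminus\{0\}$, (P4) for $G$ and (P3) for $v_k$ give $G\ge cG(x)$ in $B_{|x|}$. So $G\to\infty$ at $0$. For large $T$, the function $\phi=\min\{(G-T)_+,1\}\chi_{B_1}$ is supported in $B_{1/4}$ and equals $1$ near $0$. The pairs in $B_1\times B_1$ contribute a nonnegative amount to $\langle\LL G,\phi\rangle$. Keeping only those with one point in $B_1\setminus B_{1/2}$, we obtain
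\[
\mu=\langle\LL G,\phi\rangle\ge(cT^{p-1}-C)\int\phi>0 .
\]
By Lemma \ref{lead}, $G/\Gamma\to a>0$. Dividing $v_k$ by $a$, we may assume $a=1$.

\emph{Step 2: potentials.} Put $\widetilde v_k=v_k\chi_{B_1}$ and $\widetilde G=G\chi_{B_1}$. By (P2), $\LL\widetilde v_k=\mu_k+f_k(x,v_k)$ in $B_{1/2}$, where
\[
f_k(x,t)=2\int_{|y|>1}\big[J(t)-J(t-v_k(y))\big]K(x-y)\,dy .
\]
Define $f$ in the same way from $G$. We have $0\le f_k\le C(1+t^{p-1})$, and $f_k(x,v_k)\to f(x,G)$ in $L^1(B_{1/2})$. Dividing the bracket by $t^{p-1}$ shows that
\begin{equation}\label{mono}
t\mapsto t^{1-p}f_k(x,t)\ \text{ is nonincreasing.}
\end{equation}

For $\rho\le1/4$ let $\Phi_k\in D^{s,p}$ solve
\[
\LL\Phi_k=\nu_k:=(\mu_k+f_k(x,v_k))\chi_{B_\rho}\quad\text{in }\R^N.
\]
It is nonnegative and continuous, and $\|\nu_k\|_{L^1}\le C$. By \eqref{weak} and (P4), $\Phi_k\le C\Gamma$ outside any given ball about $0$ for large $k$. Hence $\Phi_k\to\Phi$ in the tail space and uniformly outside each such ball. The limit satisfies $\LL\Phi=\mu\delta_0+f(x,G)\chi_{B_\rho}$, so $\Phi/\Gamma\to1$ at $0$ by Lemma \ref{lead}. Comparison with $(1-\eps)\Gamma-\eps$ on annuli gives $\Phi\ge\Gamma$.

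The same argument applies to the potentials of $\mu_k\chi_{B_\rho}$, which lie below $v_k$ by (P1). Therefore
\begin{equation}\label{above}
G\ge\Gamma\quad\text{in }\R^N .
\end{equation}

\emph{Step 3: the Pohozaev inequality.} Fix $\omega\in(0,1)$ with $\omega^5p^*>p$. From now on $\rho$ is so small that $\omega\le K(x-y)/K(y)\le\omega^{-1}$ for $|x|\le\rho$ and $|y|\ge1$. Suppose that, for some $b\ge0$, $\delta>0$ and all large $k$,
\begin{equation}\label{close}
|v_k-\Phi_k-b|\le\delta\quad\text{in }B_\rho .
\end{equation}
We claim that
\begin{equation}\label{poh}
\big(b-(2p^*+1)\delta\big)\mu\le\int_{B_\rho}(G+\delta)f(x,G)\,dx<\infty .
\end{equation}
Choose $T>3\delta$, independent of $k$, with $\{\Phi_k>T\}\subset B_\rho$ and $(\frac{T-\delta}{T+\delta})^{p-1}\ge\omega$. By \eqref{mono} and \eqref{close}, $\LL\Phi_k\ge g_k(\Phi_k)$ in $\R^N$, where
\[
g_k(t)=\chi_{\{t>T\}}\big[\sigma_k(t+b-\delta)^r+\omega^2f_k(0,t+b+\delta)\big].
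\]
Choose $T_1$ with $1-((T+b+\delta)/T_1)^p\ge\omega$ and $T_1+\delta\le T_1/\omega$. On $\Omega_k=B_\rho\cap\{v_k>T_1\}$, convexity and \eqref{mono} give
\begin{align*}
p^*\widehat g_k(\Phi_k)&\ge\sigma_k\big[(v_k-2\delta)^{p^*}-T_1^{p^*}\big]+p^*\omega^2\int_{T+b+\delta}^{v_k}f_k(0,t)\,dt\\
&\ge(v_k-2p^*\delta)\mu_k-\sigma_kT_1^{p^*}+\frac{p^*}p\omega^4v_kf_k(x,v_k).
\end{align*}
On the same set, $\Phi_k\nu_k\le(v_k-b+\delta)\mu_k+\omega^{-1}v_kf_k(x,v_k)$. On $B_\rho\setminus\Omega_k$ we have $\mu_k\le\sigma_kT_1^r$. Corollary \ref{global} gives $p^*\int\widehat g_k(\Phi_k)\le\int\Phi_k\nu_k$. The terms $v_k\mu_k$ cancel, and with $c=\omega^4p^*/p-\omega^{-1}>0$ we are left with
\[
\big(b-(2p^*+1)\delta\big)\int_{\Omega_k}\mu_k+c\int_{\Omega_k}v_kf_k(x,v_k)\le o(1)+\int_{B_\rho\setminus\Omega_k}(v_k+\delta)f_k(x,v_k).
\]
The last integrand is uniformly bounded, and $\int_{\Omega_k}\mu_k\to\mu$. Fatou's lemma proves \eqref{poh}.

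\emph{Step 4: $G-\Gamma$ is bounded near $0$.} The functions $\widetilde v_k$ and $\Phi_k$ solve the same equation in $B_\rho$ and are uniformly bounded outside. By (P1), \eqref{close} holds with $b=0$ and a large $\delta$. Hence $Gf(x,G)$ is integrable near $0$.

Now $J(t)-J(t-\xi)\asymp\xi(t+\xi)^{p-2}$ for $t,\xi>0$, and $G\asymp\Gamma$ in $B_1$. So a large multiple $F$ of $f(0,\cdot)$ satisfies the hypotheses of Lemma \ref{barrier}, and
\[
0\le\LL\widetilde G=f(x,G)\le F(\Gamma)\quad\text{in }B_{1/4}\setminus\{0\}.
\]
Compare $\Phi$ and $\widetilde G$ with $(1+\eps)(\Gamma+\varphi_\rho)$ plus a constant, and let $\eps\to0$. For small $\rho$ this gives
\begin{equation}\label{Phibd}
\Gamma\le\Phi\le\Gamma+\varphi_\rho,\qquad w:=\widetilde G-\Gamma\in L^\infty(\R^N).
\end{equation}

\emph{Step 5: the oscillation of $w$.} Let $b_-\le b_+$ be the lower and upper limits of $w$ at $0$, and suppose $b_-<b_+$. Fix $\eps>0$ and put $h_-=w-b_-+\eps$, $h_+=b_++\eps-w$. These are bounded, positive near $0$, and their sum exceeds $b_+-b_-$. Let $R=\max\{2,8^{1/\kappa}\}\rho$. As $\rho\to0$, the quantities $\Ex(-h_\pm,R)$ stay bounded, while
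\[
\max\{\Ex(h_-,R),\Ex(h_+,R)\}\ge c(b_+-b_-)\rho^{-sp}.
\]
According to which excess is larger, we apply Lemma \ref{excess} to one of the pairs
\begin{align*}
V&=(1-\eps')(\Gamma+\lambda\psi_\rho)+b_--\eps,&W&=\widetilde G;\\
V&=\widetilde G,&W&=(1+\eps')(\Gamma+\varphi_\rho-\lambda\psi_\rho)+b_++\eps .
\end{align*}
Here $\eps'>0$ is small and $U=B_\rho\setminus\overline B_{\rho'}$, where $\rho'$ is so small that $V<W$ in $\overline B_{\rho'}\setminus\{0\}$. Condition \eqref{height} holds for small $\rho$, by the choice of $R$. Outside $B_\rho$ we have $W-V\ge h_-$ in the first case and $W-V\ge h_+$ in the second. By Lemma \ref{barrier}(iii), we may therefore take $\lambda=c(b_+-b_-)$, with $c$ independent of $\eps$ and $\rho$. Letting $\eps'\to0$, we find that near $0$ either
\[
w\ge b_--\eps+\lambda\qquad\text{or}\qquad w\le b_++\eps+\|\varphi_\rho\|_\infty-\lambda .
\]
Both are impossible for small $\eps$ and $\rho$. Hence $w$ has a limit $b$ at $0$, and $b\ge0$ by \eqref{above}.

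\emph{Step 6: $b=0$.} Let $\delta>0$. By \eqref{Phibd}, $|G-\Phi-b|\le\delta/4$ in $\overline B_\rho\setminus\{0\}$ for all small $\rho$. So for any $\rho'<\rho$ and large $k$, the function $|\widetilde v_k-\Phi_k-b|$ is at most $\delta/2$ in $B_\rho\setminus B_{\rho'}$, and at most $C$ outside $B_\rho$. By (P3) we also have $v_k,\Phi_k\ge c(\rho')^{-\kappa}$ in $B_{\rho'}$.

Apply Lemma \ref{excess} in $U=B_{\rho'}$, with $\Lambda=0$ and $R=M\rho'$, to the pairs $(\widetilde v_k,\Phi_k+b+\delta)$ and $(\Phi_k+b-\delta,\widetilde v_k)$. Condition \eqref{height} holds for a large fixed $M$ and small $\rho'$. Moreover $\Ex(W-V,R)\ge c\delta R^{-sp}$ and $\Ex(V-W,R)\le C\rho^{-sp}$. Taking $\rho'$ small, we obtain \eqref{close} and hence \eqref{poh}. Letting $\rho\to0$ and then $\delta\to0$ gives $b=0$.

\emph{Step 7: conclusion.} Suppose $G\not\equiv\Gamma$. Let $W=G$ in $B_1$ and $W=\min\{G,2\}$ outside. Then $W\ge\Gamma$, $W\not\equiv\Gamma$, and $\LL W\ge0$ in $B_{1/2}\setminus\{0\}$ by (P2). With $\rho$ small and $R,U$ as in Step 5, we have $\Ex(W-\Gamma,R)>0$. So Lemma \ref{excess} applies to $V=(1-\eps')(\Gamma+\lambda\psi_\rho)$, for some $\lambda>0$ independent of $\eps'$. This gives $b\ge\lambda$, a contradiction.
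\end{proof}

\section{The Upper Bound}\label{upper}

In this section we select the peaks of a solution, count them, and prove Theorem \ref{decay}. Put $\ell=u^{-1/\gamma}$ and $A=3\max\{1,C_0^{1/\gamma}\}$. As in the doubling lemma of \cite{PQS}, consider the points $z$ such that
\begin{equation}\label{doubling}
\ell\ge\ell(z)/2\quad\text{in }B_{A\ell(z)}(z).
\end{equation}
Let $\Z$ be a maximal set of such points with $|z-z'|\ge A\max\{\ell(z),\ell(z')\}$ for $z\ne z'$. It is locally finite, and its elements are called \emph{peaks}. Peaks are rescaled together with $u$.

If \eqref{doubling} fails at $x$, move to a point of $B_{A\ell(x)}(x)$ where $\ell<\ell(x)/2$, and repeat. Since $u$ is locally bounded, we stop at a point $y$ satisfying \eqref{doubling}, with $|x-y|\le2A\ell(x)$ and $\ell(y)\le\ell(x)$. By maximality some peak $z$ has $|y-z|<A\max\{\ell(y),\ell(z)\}$, and then $\ell(z)\le2\ell(y)$ by \eqref{doubling}. So for every $x$ there is a peak $z$ with
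\begin{equation}\label{near}
|x-z|\le4A\ell(x),\quad\ell(z)\le2\ell(x);\qquad\text{in particular }u\le C\dist(\cdot,\Z)^{-\gamma}.
\end{equation}
By Lemma \ref{univ}(ii),(iii), every peak satisfies
\begin{equation}\label{low}
\rho^\gamma m(z,\rho)\ge c\,(\ell(z)/\rho)^{\kappa-\gamma}\qquad\text{for }\rho\ge\ell(z).
\end{equation}

\begin{lemma}\label{whitney}
There is $\vartheta=\vartheta(N,s,p)\in(0,1)$ with the following property. Let $d=\min\{1,\dist(\cdot,\Z)\}$. For disjoint sets $E_i\subset B_{1/4}$ and $\varrho_i\le1/8$,
\[
\sum_i\A(u;E_i,\varrho_i)\le C\int_{B_9}d^{\vartheta-N}.
\]
\end{lemma}

\begin{proof}
If $|I(x,t)|>2\rho$, then $u>t$ on one of the segments from $x$ to $x\pm\rho e$. By Lemma \ref{univ}(i), the proportion of such directions is at most $C(\rho^\gamma t)^{-q}$. Taking $\rho=t^{-1/(2\gamma)}$, we find $\delta\in(0,1)$ with
\[
\fint\min\{1,|I(x,t)|\}\,de\le Ct^{-\delta}.
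\]
For $u(y)<t<u(x)$ we have $(t-u(y))/t\le Du/u(x)$. Hence
\[
\int_0^{u(x)}(t-u(y))_+^{p-1}t^{-\delta}dt\le C(Du)_+^pu(x)^{-\delta}.
\]
Next, testing the equation with $\zeta u$ gives
\[
\int\zeta u^{p^*}=2\iint(Du)_+^p\zeta(x)K+2\iint(Du)_+^{p-1}u(y)\,D\zeta\,K .
\]
The last integrand is negative only if $y\in B_1$. By Lemma \ref{univ}(i), its integral over $\{x\notin B_8\}$ is at least $-C\int_{B_1}u$. Use \eqref{keyeq} with $g(t)=t^r$, together with \eqref{avg}. The main terms cancel because the exponent is critical, and we obtain
\begin{multline*}
\sum_i\A(u;E_i,\varrho_i)\le C\int_{B_1}(1+u^p+u^{p^*-\delta})\\
+C\iint_{B_8\times B_8}\big[(Du)_+^pu(x)^{-\delta}+(Du)_+^{p-1}u(x)|x-y|\big]K .
\end{multline*}
Let $\vartheta=\min\{\gamma\delta,sp/2,1/2\}$ and recall that $u\le Cd^{-\gamma}$. The single integral has the required bound. So does the part of the double integral where $|x-y|>d(x)/20$, because $(Du)_+\le u(x)$ and $|x-y|\le C|x-y|^\vartheta$.

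Each remaining pair lies in one of a family of Whitney balls $B\subset B_9$ of bounded overlap, with radius $\rho\asymp d$ on $3B$. By Lemma \ref{univ}(iii), $u\asymp m_B:=\inf_Bu\le C\rho^{-\gamma}$ in $B$, and $[u]_B\le Cm_B\rho^\gamma$. By H\"older's inequality the contribution of $B\times B$ is at most
\[
Cm_B^{p-\delta}\rho^{\gamma p}+Cm_B^p\rho^{\gamma p+1}\le C\rho^\vartheta\le C\int_Bd^{\vartheta-N}.\qedhere
\]
\end{proof}

The next lemma shows that an isolated peak cannot disappear in a normalized limit.

\begin{lemma}\label{visible}
Let $0$ be a peak of each $u_k$, and the only one in a fixed ball. If $\ell_k(0)\to0$, then every normalized limit $G$ is unbounded near $0$.
\end{lemma}

\begin{proof}
Let $Q_k(\rho)=\rho^\gamma\inf_{B_\rho}u_k$, and let $\rho_k$ minimize $Q_k$ on $[\ell_k(0),1]$. If $G$ is bounded near $0$, then $\limsup_kQ_k(\rho)/Q_k(1)\le C\rho^\gamma$ for small $\rho$. Hence $Q_k(\rho_k)/Q_k(1)\to0$, which implies $\rho_k\to0$ and $Q_k(\rho_k)\to0$. By \eqref{low}, $\ell_k(0)/\rho_k\to0$. The solutions $\rho_k^\gamma u_k(\rho_k\,\cdot)$ are locally uniformly bounded off $0$ by \eqref{near}. By the choice of $\rho_k$, their normalized limit is at least $|x|^{-\gamma}$ in $\R^N$. By Proposition \ref{neck} it equals $a\Gamma$. This is impossible for large $|x|$, since $\kappa>\gamma$.
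\end{proof}

If there are at least two peaks, let $\gap(z)=\dist(z,\Z\setminus\{z\})$. Given $M\ge2$, call a peak $z$ \emph{minimal} if $\gap(z')\ge\gap(z)/2$ for all peaks $z'\in B_{M\gap(z)}(z)$.

\begin{lemma}\label{minimal}
There are $M\ge2$ and $c>0$, depending only on $N,s,p$, such that every minimal peak satisfies $\A(u;B_{\varrho_z}(z),\varrho_z)\ge c$, where $\varrho_z=M\gap(z)/2$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $u_k$ with $M=2k$, $c=k^{-N-sp-3}$, $z=0$ and $\gap(0)=1$. Their sets of peaks converge locally to a $\frac12$-separated set, off which $(u_k)$ is locally uniformly bounded. This set contains $z^0=0$ and a point $z^1\in\partial B_1$. Let $\ell^i\le1/A$ be the limit of $\ell_k$ at the peaks converging to $z^i$. By Lemma \ref{visible}, the normalized limit $G$ is unbounded near $z^i$ if $\ell^i=0$.

If $\inf_{B_1}u_k\to0$, then $\ell^0=\ell^1=0$ by \eqref{low}. So $G$ is unbounded near two points, against Proposition \ref{neck}. Thus $u_k$ itself converges to a positive multiple $U$ of $G$. It satisfies Lemma \ref{univ}(i), by Fatou's lemma. By Lemma \ref{rigid}, $U$ is radial and nonincreasing about some $x_0$, and hence $U\le C_0|x-x_0|^{-\gamma}$. If $\ell^i=0$, then $z^i=x_0$. If $\ell^i>0$, the convergence is uniform near $z^i$ by \eqref{doubling}, and $U(z^i)=(\ell^i)^{-\gamma}$. In both cases $|z^i-x_0|\le C_0^{1/\gamma}\ell^i\le1/3$, which contradicts $|z^1-z^0|=1$.
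\end{proof}

\begin{proposition}\label{count}
For every solution, $\sum_i\A(u;E_i,\varrho_i)\le C$ whenever the sets $E_i$ are bounded and disjoint. Moreover $\gap(z)\ge c|z|$ for all peaks outside a bounded set.
\end{proposition}

\begin{proof}
If there is only one peak, rescale and use Lemma \ref{whitney}. Otherwise let $\Z^*$ be the set of minimal peaks, $n(B)=\#(\Z^*\cap B)$ and $d_*=\min\{1,\dist(\cdot,\Z^*)\}$. The halving argument used for \eqref{near} gives
\begin{equation}\label{star}
\dist(z,\Z^*)\le2M\gap(z)\qquad\text{for }z\in\Z .
\end{equation}
On the balls $B_{d_*(z)/(8M)}(z)$, $z\in\Z\setminus\Z^*$, we therefore have $d=|\cdot-z|$ and $d_*\asymp d_*(z)$, and these balls are disjoint. Outside them $d_*\le(1+8M)d$. It follows that, for $0<\eps<1$,
\begin{equation}\label{dint}
\int_{B_9}d^{\vartheta-N}\le C\int_{B_{10}}d_*^{\vartheta-N}\le C\eps^\vartheta n(B_{11})+C\eps^{-N}.
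\end{equation}

If the balls $B_{\varrho_z}(z)$ of two minimal peaks meet, their gaps differ by a factor at most $2$. So each such ball meets a bounded number of others. Also, the number of peaks in $B_{1/8}$ with $\varrho_z>1/8$ is bounded. Choose a maximal disjoint family among the balls of the other minimal peaks in $B_{1/8}$, and apply Lemmas \ref{minimal} and \ref{whitney} and \eqref{dint}. After rescaling, we get for every $\eps>0$ and every ball
\[
n(B_\rho(x))\le\eps\,n(B_{88\rho}(x))+C_\eps .
\]
Let $n_R=\sup\{n(B_\rho(x)):B_{2\rho}(x)\subset B_R\}$, which is finite. Covering $B_\rho(x)$ by $C_N$ balls of radius $\rho/176$ centred in it, we get $n_R\le C_N(\eps n_R+C_\eps)$. Hence $\#\Z^*\le C$. The first assertion now follows from \eqref{dint} and Lemma \ref{whitney}, applied to rescalings of $u$. The second follows from \eqref{star}.
\end{proof}

\noindent\underline{\textbf{Proof of Theorem \ref{decay}}}

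\smallskip
Let $Q(R)=R^\gamma m(0,R)$. For a sequence $R_k\to\infty$ put $u_k=R_k^\gamma u(R_k\,\cdot)$. We first prove the following claim.

\smallskip
$(*)$ \emph{If $(u_k)$ is not locally uniformly bounded in $\R^N\setminus\{0\}$, then along a subsequence $\limsup_kQ(\rho R_k)/Q(R_k)=O(\rho^\gamma)$ as $\rho\to0$.}

\smallskip
By \eqref{near} there are peaks $z_k$ of $u_k$ with $z_k\to\bar z\neq0$ and $\ell_k(z_k)\to0$. By Proposition \ref{count} their gaps are bounded below, and the sets of peaks converge to a set which is discrete in $\R^N\setminus\{0\}$. By Lemma \ref{visible}, the normalized limit $G$ is unbounded near $\bar z$. If $Q(R_k)\to0$, then $G=a\Gamma(\cdot-\bar z)$ by Proposition \ref{neck}. Otherwise $u_k$ converges to a positive multiple $U$ of $G$. For each $j$, the annuli $R_k(B_j\setminus B_{1/j})$ are disjoint along a further subsequence. So Proposition \ref{count} and Lemma \ref{rigid}(i) give $\A(U;B_j\setminus B_{1/j},j)=0$. By Lemma \ref{rigid}(ii), $U$ is radial and nonincreasing about a point, which must be $\bar z$. In both cases $G$ is bounded near $0$, and $(*)$ follows.

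Suppose that $\liminf_{R\to\infty}Q(R)>0$. Since $Q\le C_0$, the conclusion of $(*)$ never holds. Thus $|x|^\gamma u$ is bounded, and we are in case (ii).

Suppose now that $\liminf Q=0$. Call $R\ge1$ a \emph{record} if $Q(R)=\min_{[1,R]}Q$. There are arbitrarily large records. Let $R_k\to\infty$ be any sequence of them. Then $Q(R_k)\to0$, and the normalized functions satisfy $v_k\ge\rho^{-\gamma}$ in $B_\rho$ for $1/R_k\le\rho\le1$. By $(*)$, $(u_k)$ is locally uniformly bounded off $0$. Proposition \ref{neck} gives $v_k\to a\Gamma$ locally uniformly off $0$. Hence $\inf_{B_\rho}v_k\to a\rho^{-\kappa}$ uniformly for $1\le\rho\le4$, and $a=1$.

Fix a small $\eps>0$. If $R$ is a large enough record, it follows that a minimum point $R'$ of $Q$ in $[R,4R]$, which is again a record, satisfies
\[
R'\ge2R,\qquad m(0,R')\le(R'/R)^{\eps-\kappa}m(0,R),\qquad u\le2m(0,R)\ \text{ in }B_{4R}\setminus B_R .
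\]
Iterating, we get $u=O(|x|^{\eps-\kappa})$. Since $\kappa>\gamma$, Lemma \ref{univ}(iii) and summation over dyadic annuli show that $u\in D^{s,p}$. Since $\kappa r>N$, also $u^r\in L^1$. Now \eqref{weak} and Lemma \ref{univ}(iii) give $u=O(|x|^{-\kappa})$, and Lemma \ref{univ}(ii) gives the matching lower bound. This is case (i).\hfill\qed

\section{Radial Symmetry}\label{symm}

By Lemma \ref{rigid}(ii), it suffices to show that $\A(u;B_j,j)=0$ for every $j$.

\medskip\noindent\underline{\textbf{Proof of Theorem \ref{main} for $(b)$}}

\smallskip
We are in case (i) of Theorem \ref{decay}, so $[u]^p=\int u^{p^*}$. Corollary \ref{global} with $g(t)=t^r$ gives $\A(u;B_j,j)=0$.\hfill\qed

\medskip\noindent\underline{\textbf{Proof of Theorem \ref{main} for $(a)$}}

\smallskip
Here constants may depend on $u$ and $j$. By Theorem \ref{decay}, $u\le C(1+|x|)^{-\gamma}$. Put $\sigma=1+\min\{|x|,|y|\}$. By Lemma \ref{univ}(iii), the pairs with $2^i\le\sigma<2^{i+1}$ carry energy at most $C$. Hence, for $R\geq 2$,
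\begin{equation}\label{logE}
\iint\sigma^{-1}|Du|^pK<\infty,\qquad[u]_{B_R}^p\le C\log R .
\end{equation}
Choose $\alpha\in C_c^\infty(\R)$ with $0\le\alpha\le1$ and $\alpha=1$ on $[-3j,3j]$. Set
\[
X(t)=\int_0^t\alpha,\qquad Y(x)=\fint X(x\cdot e)\,e\,de .
\]
Then $Y$ is bounded, $\dv Y=\fint\alpha(x\cdot e)\,de$, and $|\nabla Y|\le C\dv Y\le C/(1+|x|)$.

For large $R$, apply Proposition \ref{key} to $R^\gamma u(R\,\cdot)$ with the weight $\alpha(R\,\cdot)$, so that $\Lambda\le C/R$. After scaling back, the two error terms are at most a constant times
\[
R^{-sp}\int_{B_R}\frac{u^p}{1+|x|}+\frac1R[u]^p_{B_{8R}}+\iint\sigma^{-1}\min\Big\{1,\frac{|x-y|}R\Big\}|Du|^pK ,
\]
which tends to zero by \eqref{logE}. The rescaled kernels satisfy $\fint|\mathcal K_e|\,de\le C\sigma^{-1}K$. Indeed, one uses the boundedness of $X$ if $|x-y|>\sigma/2$, and the bound on $\dv Y$ along the segment $[x,y]$ otherwise. Their averages converge pointwise to the symmetric kernel
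\[
K_Y=\big(\dv Y(x)+\dv Y(y)\big)K+\big(Y(x)-Y(y)\big)\cdot\nabla K .
\]
Dominated convergence and Fatou's lemma give
\begin{equation}\label{PY}
c\,\A(u;B_j,j)\le\mathcal P(Y):=\frac1p\iint|Du|^pK_Y-\frac1{p^*}\int u^{p^*}\dv Y .
\end{equation}
By Lemma \ref{pohozaev}, $\mathcal P(Y_R)=0$ for $Y_R=\zeta(\cdot/R)Y$. These fields satisfy $|K_{Y_R}|\le C\sigma^{-1}K$ and $|\dv Y_R|\le C/(1+|x|)$, uniformly in $R$. Hence $\mathcal P(Y)=0$, and the proof is complete.\hfill\qed

\appendix
\section{}

We first give the approximation used in Proposition \ref{key}. It is an infimal convolution with a large power, as in \cite{JJ,KKL}.

\begin{lemma}\label{infconv}
Let $w,g$ be as in Proposition \ref{key}. Set $\varphi(z)=|z|^l/\eps$ with $l=\max\{2,\frac p{p-1}\}$, and
\[
v(x)=\min_y\{w(y)+\varphi(x-y)\}.
\]
Then $v$ is locally Lipschitz, $0\le v\le w$, and $v\to w$ locally uniformly and in $W^{s,p}_{\rm loc}$ as $\eps\to0$. If $h\ge0$ is bounded, supported in a fixed ball, and zero a.e.\ on $\{\nabla v=0\}$, then
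\begin{equation}\label{fatou}
\liminf_{n\to\infty}\int h\,\LL_nv\ge\int h\,\big(g(v)-Cv^{p-1}-o(1)\big),
\end{equation}
where $o(1)\to0$ as $\eps\to0$, independently of $h$. For fixed $\eps$, the functions $\LL_nv$ are locally bounded below, uniformly in $n$.
\end{lemma}

\begin{proof}
It is standard that $v$ is locally semiconcave, and that $v\to w$ and $y_x-x\to0$ locally uniformly, where $y_x$ is a minimum point. With $\xi=x-y_x$ we have $v(x+z)-v(x)\le\varphi(\xi+z)-\varphi(\xi)$, so $\LL_nv(x)\ge\LL_n\varphi(\xi)$. For bounded $\xi$ and $|z|\le1$,
\[
\big|J(\varphi(\xi+z)-\varphi(\xi))-J(\nabla\varphi(\xi)\cdot z)\big|\le C_\eps|z|^p\big(1+|\cos\angle(\xi,z)|^{p-2}\big),
\]
where the cosine term is omitted if $\xi=0$. This is clear for $p\ge2$. For $p<2$, use $|J(a+b)-J(a)|\le C|a|^{p-2}|b|$ if $|z|\le|\xi|$, and $|J(a+b)-J(a)|\le C|b|^{p-1}$ otherwise. The right side is integrable against $K_\infty$, and $J(\nabla\varphi(\xi)\cdot z)$ is odd in $z$. Hence $\LL_nv\ge-C_\eps$ locally.

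At a.e.\ $x$ with $\nabla v(x)\ne0$, the function $v$ has a second order Taylor expansion, and the same kind of estimate gives $\LL_nv(x)\to\LL_\infty v(x)$. The function $v(\cdot+\xi)-\varphi(\xi)$ lies below $w$ and touches it at $y_x$. So $w$ is touched from below at $y_x$ by a paraboloid $P$ with nonzero gradient. Since $K-K_\infty$ is bounded and integrable and $w\ge0$, (P5) gives
\[
\LL_\infty v(x)\ge\liminf_{\rho\to0}\LL_\infty P_\rho(y_x)\ge g(w(y_x))-Cw(y_x)^{p-1}.
\]
Fatou's lemma yields \eqref{fatou}.

Where $\nabla v=0$ we have $\nabla\varphi(\xi)=0$, and so $v=w$. Thus \eqref{fatou} applies to $h=(w-v)\chi^p$ with $0\le\chi\in C_c^\infty$, and gives $\iint J(Dv)\,Dh\,K_\infty\ge-o(1)$. Let $\|\cdot\|$ be the $L^p$ norm for the measure $\max\{\chi(x),\chi(y)\}^pK_\infty\,dx\,dy$. Since $v\to w$ locally uniformly, H\"older's inequality gives
\[
\|Dv\|^p\le\|Dv\|^{p-1}\big(\|Dw\|+o(1)\big)+o(1).
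\]
So $\limsup\|Dv\|\le\|Dw\|$. Together with pointwise convergence, this implies $\|Dv-Dw\|\to0$.
\end{proof}

The last lemma is the Pohozaev identity for compactly supported fields, with $\mathcal P$ as in \eqref{PY}; compare \cite{Or}. The regularity it needs is obtained by a convexity argument in the manner of Savar\'e \cite{Sa}.

\begin{lemma}\label{pohozaev}
Let $s>\frac12-\frac1p$ and let $u$ be a bounded solution. Then $\mathcal P(Y)=0$ for every $Y\in C_c^\infty(\R^N;\R^N)$.
\end{lemma}

\begin{proof}
Let the ball $B$ contain the support of $Y$. For small $\tau$ put $u_\tau=u\circ(\mathrm{id}+\tau Y)^{-1}$, $w_\tau=u_\tau-u$ and
\[
j(\tau)=\frac1p\iint_{\R^{2N}\setminus(B^c\times B^c)}|Du_\tau|^pK-\frac1{p^*}\int_Bu_\tau^{p^*}.
\]
A change of variables shows that $j$ is smooth and $j'(0)=\mathcal P(Y)$. Let $P=\max\{p,2\}$ and $s_0=sp/P$. On bounded intervals the first order Taylor remainder of $|t|^p$ is at least $c$ times the $P$-th power of the increment. Also $u$ is bounded away from zero on $B$. The linear terms cancel by the equation, so
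\begin{equation}\label{breg}
j(\tau)-j(0)\ge c[w_\tau]_{W^{s_0,P}}^P-C\|w_\tau\|_{L^2}^2 .
\end{equation}

Suppose that $u\in W^{\beta,P}_{\rm loc}$ with $0<\beta<1$; this is true for $\beta=s_0$. Interpolation between $L^P$ and $W^{1,P}$ gives $\|w_\tau\|_{L^2}\le C|\tau|^\beta$. Adding \eqref{breg} for $\tau$ and $-\tau$, we obtain $[w_\tau]_{W^{s_0,P}}\le C|\tau|^{2\beta/P}$. Take $Y$ equal to an arbitrary unit vector on a given ball. Then the second differences of $u$ with step $\tau$ are $O(|\tau|^{s_0+2\beta/P})$ in $L^P_{\rm loc}$. Hence $u\in W^{\beta',P}_{\rm loc}$ for every $\beta'<\min\{1,s_0+2\beta/P\}$.

The assumption on $s$ means that $s_0+1/P>1/2$. So finitely many steps give some $\beta>1/2$. Then \eqref{breg} yields $j(\tau)-j(0)\ge-C|\tau|^{2\beta}$ for both signs of $\tau$, and $j'(0)=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BM} B. Barrios and M. Medina, Equivalence of weak and viscosity solutions in fractional non-homogeneous problems, \emph{Math. Ann.} 381 (2021).
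\bibitem{BRS} A. Biswas, S. Roy and A. Sen, Strong comparison principle and symmetry results for the fractional $p$-Laplacian, arXiv:2606.08559.
\bibitem{BMS} L. Brasco, S. Mosconi and M. Squassina, Optimal decay of extremals for the fractional Sobolev inequality, \emph{Calc. Var. PDE} 55 (2016).
\bibitem{Br} F. Brock, Continuous rearrangement and symmetry of solutions of elliptic problems, \emph{Proc. Indian Acad. Sci. Math. Sci.} 110 (2000).
\bibitem{CGS} L. Caffarelli, B. Gidas and J. Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, \emph{Comm. Pure Appl. Math.} 42 (1989).
\bibitem{CMR} G. Catino, D. Monticelli and A. Roncoroni, On the critical $p$-Laplace equation, \emph{Adv. Math.} 433 (2023).
\bibitem{CL} W. Chen and C. Li, Maximum principles for the fractional $p$-Laplacian and symmetry of solutions, \emph{Adv. Math.} 335 (2018).
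\bibitem{CLO} W. Chen, C. Li and B. Ou, Classification of solutions for an integral equation, \emph{Comm. Pure Appl. Math.} 59 (2006).
\bibitem{Co} M. Cozzi, Regularity results and Harnack inequalities for minimizers and solutions of nonlocal problems: a unified approach via fractional De Giorgi classes, \emph{J. Funct. Anal.} 272 (2017).
\bibitem{DMMS} L. Damascelli, S. Merch\'an, L. Montoro and B. Sciunzi, Radial symmetry and applications for a problem involving the $-\Delta_p(\cdot)$ operator and critical nonlinearity in $\R^N$, \emph{Adv. Math.} 265 (2014).
\bibitem{DV} M. Delgadino and M. Vaughan, Continuous symmetrizations and uniqueness of solutions to nonlocal equations, preprint (2023).
\bibitem{DQ} L. Del Pezzo and A. Quaas, The fundamental solution of the fractional $p$-Laplacian, arXiv:2307.07621.
\bibitem{DJKT} R. Dhanya, R. Jana, U. Kumar and S. Tiwari, Fine boundary regularity for the fractional $(p,q)$-Laplacian, arXiv:2406.07995.
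\bibitem{DKP} A. Di Castro, T. Kuusi and G. Palatucci, Nonlocal Harnack inequalities, \emph{J. Funct. Anal.} 267 (2014).
\bibitem{GHPY} Y. Guo, Y. Hu, S. Peng and T. Yuan, Classification of positive solutions to the critical Lane--Emden system, arXiv:2610.27875.
\bibitem{IMS16} A. Iannizzotto, S. Mosconi and M. Squassina, Global H\"older regularity for the fractional $p$-Laplacian, \emph{Rev. Mat. Iberoam.} 32 (2016).
\bibitem{IMS20} A. Iannizzotto, S. Mosconi and M. Squassina, Fine boundary regularity for the degenerate fractional $p$-Laplacian, \emph{J. Funct. Anal.} 279 (2020).
\bibitem{JJ} V. Julin and P. Juutinen, A new proof for the equivalence of weak and viscosity solutions for the $p$-Laplace equation, \emph{Comm. PDE} 37 (2012).
\bibitem{KV} S. Kichenassamy and L. V\'eron, Singular solutions of the $p$-Laplace equation, \emph{Math. Ann.} 275 (1986).
\bibitem{KL} M. Kim and S.-C. Lee, Singularities of solutions of nonlocal nonlinear equations, preprint (2024).
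\bibitem{KKL} J. Korvenp\"a\"a, T. Kuusi and E. Lindgren, Equivalence of solutions to fractional $p$-Laplace type equations, \emph{J. Math. Pures Appl.} 132 (2019).
\bibitem{KKP} J. Korvenp\"a\"a, T. Kuusi and G. Palatucci, Fractional superharmonic functions and the Perron method for nonlinear integro-differential equations, \emph{Math. Ann.} 369 (2017).
\bibitem{Le} P. Le, Critical anisotropic $p$-Laplace equations without finite energy: classification and a Schoen-type Harnack inequality, arXiv:2610.00337.
\bibitem{LSW} J. Li, Y. Shen and Z. Wang, Asymptotic behaviors of solutions to the critical fractional $p$-Laplace equations with Hardy potential, arXiv:2611.15648.
\bibitem{Li} Y. Y. Li, Remark on some conformally invariant integral equations: the method of moving spheres, \emph{J. Eur. Math. Soc.} 6 (2004).
\bibitem{LZ} Y. Y. Li and M. Zhu, Yamabe type equations on three dimensional Riemannian manifolds, \emph{Commun. Contemp. Math.} 1 (1999).
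\bibitem{MW} L. Mei and J. Wei, A proof of the fractional Lane--Emden conjecture, arXiv:2610.10188.
\bibitem{OA} OpenAI, The subcritical H\'enon--Lane--Emden conjecture, preprint (2026), github.com/openai/math.
\bibitem{Or} A. Ortega, Boundary concentration and Pohozaev identity for the fractional $p$-Laplacian, arXiv:2611.27394.
\bibitem{Ou} Q. Ou, On the classification of entire solutions to the critical $p$-Laplace equation, \emph{Math. Ann.} 392 (2025).
\bibitem{PQS} P. Pol\'a\v cik, P. Quittner and P. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems, I, \emph{Duke Math. J.} 139 (2007).
\bibitem{Sa} G. Savar\'e, Regularity results for elliptic equations in Lipschitz domains, \emph{J. Funct. Anal.} 152 (1998).
\bibitem{Sc} B. Sciunzi, Classification of positive $\mathcal D^{1,p}(\R^N)$-solutions to the critical $p$-Laplace equation in $\R^N$, \emph{Adv. Math.} 291 (2016).
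\bibitem{Ve} J. V\'etois, A priori estimates and application to the symmetry of solutions for critical $p$-Laplace equations, \emph{J. Differential Equations} 260 (2016).
\bibitem{XY} M. Xu and H. Yang, Isolated singularities of weak solutions to the quasilinear Lane--Emden equation, arXiv:2611.30803.
\end{thebibliography}

\end{document}
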